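# THE DIRICHLET PROBLEM FOR THE FOCUSING NLS EQUATION ON THE SEMILINE AT LARGE TIMES

Claude

*Autonomous unpublished manuscript*

**Abstract.** The focusing nonlinear Schrödinger equation is considered on the semiline, with decaying initial and Dirichlet data of arbitrary size. The unknown Neumann value is shown to be integrable in time, and its leading term, of order $t^{-3/2}$, is computed. The solution is then shown to approach, uniformly on the semiline, a sum of outgoing reflectionless solutions, and the limiting distribution of its mass over velocities is found. Nothing is assumed about the spectrum: multiple eigenvalues, infinitely many eigenvalues and real spectral singularities are all allowed.

## 1 Introduction

A soliton equation on the semiline describes a medium driven from one end. When the drive dies out, one expects to be left with outgoing solitons and dispersing radiation.

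The obstacle to a proof is that the evolution of the spectral data involves a boundary value which is not given. For the nonlinear Schrödinger (NLS) equation, Degasperis, Manakov and Santini [1] eliminated this value and recast the problem as a forced one on the whole line. They suggested that the large time behaviour could then be read off from the whole-line theory. For the focusing Dirichlet problem with large data this behaviour has remained unproved, and even the integrability of the unknown boundary value has been open [7]. Here we treat that problem,

$$iq_t+q_{xx}+2|q|^2q=0\quad(x,t>0),\qquad q(x,0)=q_0(x),\qquad q(0,t)=v(t),\tag{1}$$

assuming only that

$$q_0\in H^2,\quad x^2q_0\in L^2,\quad v\in C^2,\quad v(0)=q_0(0),\quad \langle t\rangle v,\ \langle t\rangle v'\in L^1\cap L^2,\tag{2}$$

where $\langle t\rangle=1+|t|$. There is a unique global solution $q\in C(H^2)\cap C^1(L^2)$ [2]. The unknown boundary value is $w(t)=q_x(0,t)$.

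In §2 we restrict the spectral variable to a quadrant and eliminate the *given* value $v$. What remains is a scattering problem in time with potential $w$. We derive for it a Marchenko equation in which no discrete spectrum appears, and obtain $w\in L^1$ together with its $t^{-3/2}$ tail (Theorem 1). In §3 we identify the weak limits of the Jost solutions along rays, using the inner–outer factorization of the limiting spectral function. This gives the resolution into solitons and the distribution of mass (Theorem 2). Earlier work is discussed in §4.

Throughout, $\|\cdot\|$ is an $L^2$ norm, and constants in $\lesssim$ depend only on the data. The closed first and second quadrants are $D_1$ and $D_2$. The Hardy spaces of the upper half-plane are $\mathcal H^p$; their standard properties are in [3]. We write $e_1,e_2$ for the standard basis of $\mathbb C^2$, $\sigma_3=\mathrm{diag}(1,-1)$, $f^\perp=(-\bar f_2,\bar f_1)^T$ and $\hat A(\lambda)=\int e^{i\lambda\tau}A(\tau)\,d\tau$.

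## 2 The Large Time Behaviour: The Unknown Boundary Value

### 2.1 A priori bounds

The mass $I_1=\|q\|^2$, the momentum $I_2=\mathrm{Im}\int\bar qq_x$ and the energy $I_3=\|q_x\|^2-\int|q|^4$ satisfy

$$I_1'=2\,\mathrm{Im}(\bar vw),\qquad I_2'=|w|^2+|v|^4-\mathrm{Im}(\bar vv'),\qquad I_3'=-2\,\mathrm{Re}(\bar v'w).\tag{3}$$

Since $\int|q|^4\le2I_1^{3/2}\|q_x\|$, we have $\|q_x\|^2\le2I_3+4I_1^3$. Hence $|I_2|\le(2I_1|I_3|)^{1/2}+2I_1^2$.

Choose $t_0$ with $\delta=\|v\|_{H^1(t_0,\infty)}\le1/6$, and put $\omega=\|w\|_{L^2(t_0,t)}$. Both $I_1(t)$ and $|I_3(t)|$ are at most $\mathrm{const}+2\delta\omega$. The momentum identity then gives $\omega^2\le\mathrm{const}\,(1+\omega)+16\delta^2\omega^2$, so $\omega$ is bounded. Together with the usual inequality $\frac d{dt}\|xq\|\le2\|q_x\|$, this yields

$$w\in L^2(0,\infty),\qquad\|q(t)\|_{H^1}\lesssim1,\qquad\|xq(t)\|\lesssim\langle t\rangle.\tag{4}$$

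### 2.2 The spectral transform and its properties

Both halves of the Lax pair will be reduced to the system

$$f'(s)=\begin{pmatrix}0&-\bar p(s)\\p(s)&-i\lambda\end{pmatrix}f(s),\qquad p\in L^2(0,\infty)\text{ continuous}.\tag{5}$$

Let $T(s,s')$ map $f(s')$ to $f(s)$. Because $(|f|^2)'=2\,\mathrm{Im}\lambda\,|f_2|^2$, it is unitary for real $\lambda$, and it is a contraction whenever $(s'-s)\,\mathrm{Im}\lambda\ge0$.

Let $s<s'$. The Volterra series gives $Te_1=e_1+\hat K$, where $K$ is supported and continuous on $[0,s'-s]$ and $K_1(0)=-\int_s^{s'}|p|^2$. For real $\lambda$, unitarity gives $|Te_1-e_1|^2=-2\,\mathrm{Re}\,\hat K_1$. By Fourier inversion at $\tau=0$,

$$\int_{\mathbb R}|T(s,s')e_1-e_1|^2d\lambda=2\pi\int_s^{s'}|p|^2.\tag{6}$$

On the real axis the second column is $e^{i\lambda(s'-s)}(Te_1)^\perp$. Duhamel's formula and (6) therefore give, there,

$$|\partial_\lambda T(0,s)|\le s,\qquad\big\|\partial_\lambda\big[T(0,s)-\mathrm{diag}(1,e^{i\lambda s})\big]\big\|\lesssim s\|p\|.\tag{7}$$

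By (6) and the identity $T(s,s'')e_1-T(s,s')e_1=T(s,s')[T(s',s'')e_1-e_1]$, the Jost solution $J(s)=\lim_{s''\to\infty}T(s,s'')e_1$ exists in $e_1+\mathcal H^2$. Taking $s'=s+\tau$ in the same identity, we get

$$J(s)=e_1+\hat A_s,\qquad\|A_s\|_{L^2(\tau,\infty)}\le\|p\|_{L^2(s+\tau,\infty)},\quad\text{with equality at }\tau=0.\tag{8}$$

Moreover $|J|\le1$, with equality a.e. on $\mathbb R$. For $\mathrm{Im}\lambda>0$, $J(s)\to e_1$ as $s\to\infty$.

The $x$-part of the Lax pair is (5) with $p=q(\cdot,t)$ and $\lambda=2k$. Call its Jost solution $\psi(x,t,k)$. Since $q(\cdot,t)\in L^1$, it is continuous and nowhere zero in $\mathrm{Im}\,k\ge0$, and it tends to $e_1$ as $k\to\infty$. Its boundary value

$$y(k,t)=\psi(0,t,k)=(\alpha,\beta)^T$$

is the first column of the scattering matrix $S$ of [1]. By (4), (8) and the $L^2$ boundedness of the Fourier and Laplace transforms, we have in $L^2(\partial D_1,|dk|)$

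$$\|y-e_1\|\lesssim1,\qquad\|\partial_ky\|\lesssim\langle t\rangle,\qquad\|\partial_k^2y(\cdot,0)\|<\infty.\tag{9}$$

For $k=i\eta$ the Volterra equations read

$$\psi_1=1+\int_x^\infty\bar q\psi_2\,dx',\qquad\psi_2=-\int_x^\infty e^{-2\eta(x'-x)}q\psi_1\,dx'.$$

They give $\|\psi_2\|_{L^2_x}\lesssim1/\eta$, and so $\psi_1=1+O(1/\eta)$. By the $H^1$ bound, $2\eta\psi_2+q$ is then $O(\eta^{-1/2})$ in $L^\infty_x$ and $O(\eta^{-1})$ in $L^2_x$. Thus, as $\eta\to\infty$, uniformly in $x$ and $t$,

$$2\eta\,\psi_2=-q+O(\eta^{-1/2}),\qquad2\eta(1-\psi_1)=\int_x^\infty|q|^2dx'+O(\eta^{-1}).\tag{10}$$

With $z=4k^2$, the $t$-part of the Lax pair at $x=0$ is

$$y_t=(L+G)y,\quad L=\begin{pmatrix}0&i\bar w\\iw&-iz\end{pmatrix},\quad G=2kV-i|v|^2\sigma_3,\quad V=\begin{pmatrix}0&-\bar v\\v&0\end{pmatrix}.\tag{11}$$

For $x>0$, $\psi$ obeys the same equation with $q,q_x$ in place of $v,w$. The system $f_t=Lf$ is (5) with $p=iw$ and $\lambda=z$. *From now on $T$, $J$ and $A_t$ refer to this system.*

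### 2.3 Elimination of the given boundary value

Restrict $k$ to $D_1$, so that $z$ ranges over the closed upper half-plane. Put

$$\kappa=\frac{2k}{z+i},\qquad\tilde y=(I+i\kappa V\sigma_3)\,y.$$

If $W$ is the off-diagonal part of $L$, direct computation gives

$$\tilde y_t=L\tilde y+Ry,\qquad R=\kappa R_1+\frac{|v|^2}{z+i}\sigma_3,\qquad R_1=iV'\sigma_3+i[V\sigma_3,W]+(i+|v|^2)V.\tag{12}$$

By (2) and (4), $\langle t\rangle R_1\in L^1$. The commutator is diagonal, so the off-diagonal entries of $\langle t\rangle R_1$ are also in $L^2$. Define

$$F(z,t)=\tilde y(k,t)+\int_t^\infty T(t,s)R(s)\,y(k,s)\,ds.\tag{13}$$

This is a bounded solution of $F_t=LF$, analytic in $\mathrm{Im}\,z>0$ and continuous up to the real axis. We have $F-y\to0$ uniformly as $t\to\infty$, and $F(z,0)\to e_1$ as $z\to\infty$.

The vector $F(z,0)$ never vanishes. Otherwise $F(z,t)=0$ for all $t$, and so $y(k,t)\to0$. But (11) gives $\partial_t|y|^2\ge-4|k||v||y|^2$, which rules this out because $v\in L^1$. By compactness, $\inf_z|F(z,0)|>0$.

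For $\mathrm{Im}\,z>0$ the determinant $\det(F,J)$ is bounded in $t$ and proportional to $e^{-izt}$, hence zero. Therefore

$$F=\rho(z)J,\qquad\rho(z)=\lim_{t\to\infty}\alpha(k,t),\qquad0<\inf|F(\cdot,0)|\le|\rho|\le1.\tag{14}$$

### 2.4 The singularity at the origin

On the real $z$-axis, $\kappa'$ fails to be square integrable only at $z=0$. Let $\mathcal A$ be the Banach space of bounded, locally absolutely continuous functions on $\mathbb R$ such that

$$f'=\ell_+(f)\,\kappa'+\ell_-(f)\,\bar\kappa'+h,\qquad h\in L^2.$$

The constants $\ell_\pm(f)$ are unique, and the norm is $\|f\|_\infty+|\ell_+|+|\ell_-|+\|h\|$. Let $\mathcal A_+$ be the subspace where $\ell_-=0$.

If $f\in\mathcal A$, then $f-f(0)=O(|z|^{1/2})$, so $(f-f(0))\kappa'\in L^2$. It follows that $\mathcal A$ is closed under products and under composition with functions smooth near the closure of the range. The functionals $\ell_\pm$ obey the chain rule at $z=0$, and $\ell_+(\bar f)=\overline{\ell_-(f)}$.

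We claim that $F(\cdot,0)\in\mathcal A_+$, and check this on the four parts of (13).

i) Suppose $f(k)$ has two derivatives in $L^2$ on $\partial D_1\cap\{|k|\le1\}$, with $f$ and $f_k$ continuous at the corner. Then near $z=0$

$$\partial_zf=\frac{f_k}{8k}=\frac i2f_k(0)\,\kappa'+O(|z|^{-1/4}).\tag{15}$$

On $|k|\ge1$ we have $\int|\partial_zf|^2dz\lesssim\int|f_k|^2|dk|$. Hence, by (9), $y(\cdot,0)$ and $\tilde y(\cdot,0)$ lie in $\mathcal A_+$.

ii) On $\partial D_1\cap\{|k|\le1\}$ the propagator of (11) is bounded, since $L$ is skew-Hermitian and $G$ is integrable. By Duhamel's formula its $j$-th $k$-derivative on $[0,s]$ is $O(\langle s\rangle^j)$, and the same holds for $T(0,s)$. Using (15) there, and (7), (9) elsewhere, we find that $(z+i)^{-1}T(0,s)\sigma_3y(s)$ has norm $O(\langle s\rangle^2)$ in $\mathcal A_+$. This is integrable against $|v(s)|^2$.

iii) Let $g=T(0,s)R_1(y-e_1)$. Then

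$$(\kappa g)'=\kappa'g(0)+\kappa'(g-g(0))+\kappa(\partial_zT)R_1(y-e_1)+\frac\kappa{8k}TR_1\partial_ky.$$

Here $|g-g(0)|\lesssim\langle s\rangle|R_1|\min(1,|k|^{1/2})$, and $|\kappa|^2(1+|k|^{-2})\,dz\lesssim|dk|$. By (7) and (9), $\kappa g$ has norm $O(\langle s\rangle|R_1(s)|)$ in $\mathcal A_+$, which is integrable.

iv) The remaining part is $\kappa\int_0^\infty T(0,s)R_1e_1\,ds$. The integral is bounded. By (7), its derivative equals $ie_2\int_0^\infty e^{izs}s(R_1)_{21}\,ds$ up to an $L^2$ function, and this expression is in $L^2$ by Plancherel's theorem.

The claim follows. In particular $\log|F(\cdot,0)|^2\in\mathcal A$, and its derivative can be written as $2\,\mathrm{Re}(m\kappa'+h)$ with $m\in\mathbb C$ and $h\in\mathcal H^2$. Since $|\rho|=|F|$ a.e. on $\mathbb R$, the harmonic function

$$\mathrm{Re}\Big(\log\rho-m\kappa-\int_0^zh\Big)$$

has constant boundary values. It is $O(\langle z\rangle^{1/2})$, so it is constant. Thus $\rho$ is continuous up to the axis, $\rho\in\mathcal A_+$, and $J(0)=F(\cdot,0)/\rho\in\mathcal A_+$.

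We shall need the number

$$\ell=\det(J,\ell_+J)=\frac{i}{2\rho(0)^2}\det(F,F_k),\qquad\text{evaluated at }k=t=0.$$

At $k=0$ we have $\mathrm{tr}\,L=0$ and $\partial_kL=0$, so $\det(F,F_k)$ does not depend on $t$. Also $\partial_ty_k=(L+G)y_k+2Vy$ there. Hence $y_k(0,t)$ is bounded, and $\partial_t\det(y,y_k)=2(v\alpha^2+\bar v\beta^2)$.

For $0\le k\le1$ we have $F=y+\int_t^\infty T(t,s)Gy\,ds$, because both sides solve $f_t=Lf$ and their difference tends to zero. Differentiating at $k=0$ shows that $F_k-y_k\to0$ as $t\to\infty$. Consequently

$$\ell=\frac{i\Lambda}{2\rho(0)^2},\qquad\Lambda=(\alpha\beta_k-\beta\alpha_k)\big|_{k=t=0}+2\int_0^\infty(v\alpha^2+\bar v\beta^2)\big|_{k=0}\,dt.\tag{16}$$

### 2.5 A Marchenko equation without discrete spectrum

The usual reflection coefficient has $\bar J_1(0)$ as its denominator, and we know nothing about the zeros of this function. We can, however, choose another denominator.

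The components of $F(\cdot,0)$ belong to the disc algebra in the variable $(z-i)/(z+i)$ and have no common zero. They therefore generate the unit ideal [3, Ch. V]. Approximating the Bézout coefficients by polynomials in that variable, we obtain rational $g_1,g_2\in\mathcal H^\infty$ with $|g_1F_1+g_2F_2|\ge1/2$ at $t=0$. Put

$$d=g_1J_1(0)+g_2J_2(0),\qquad r=\frac{\bar g_1J_2(0)-\bar g_2J_1(0)}{\bar d}.$$

Then $1/d\in\mathcal H^\infty$ and $r\in\mathcal A$. On the real axis $\bar g/\bar d=J(0)-rJ(0)^\perp$, where $g=(g_1,g_2)^T$. Applying $T(0,t)^{-1}=T(0,t)^\dagger$ gives

$$J(t)-re^{-izt}J(t)^\perp=T(0,t)^\dagger\,\bar g/\bar d\ \in\ \overline{\mathcal H^\infty}.\tag{17}$$

Applying $\ell_+$ to $|J(0)|^2=1$ shows that $\ell_+J=\ell J^\perp$ at $z=0$. Hence $\ell_+(r)=\ell$, whatever the choice of $g$.

The function $f_0=\int_1^\infty e^{iz\tau}\tau^{-3/2}d\tau$ differs from $-2\sqrt\pi e^{-i\pi/4}\sqrt z$ by an entire function, and $f_0'=O(1/|z|)$ for large real $z$. So $f_0\in\mathcal A_+$, with $\ell_+(f_0)=-2\sqrt\pi e^{i\pi/4}$. After subtracting multiples of $f_0$ and $\bar\kappa$ from $r$, we are left with a function whose derivative is in $L^2$. The inverse transform of $\bar\kappa$ is supported in $\tau\le0$. Thus $r=\hat\Omega$, where the distribution $\Omega$ satisfies

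$$\tau\big(i\Omega(\tau)-C\tau^{-3/2}\big)\in L^2(1,\infty),\qquad C=\frac{e^{-i\pi/4}\Lambda}{4\sqrt\pi\,\rho(0)^2}.\tag{18}$$

For $t\ge1$ let $\mathsf H_t$ be the operator on $L^2(0,\infty)$ with kernel $\Omega(t+\tau+\tau')$. By (18), its Hilbert–Schmidt norm is $O(t^{-1/2})$, and $\|\Omega\|_{L^2(t,\infty)}=O(t^{-1})$. The inverse transform of (17) vanishes for $\tau>0$, which means that

$$A_{t,2}=\Omega(t+\cdot)+\mathsf H_t\bar A_{t,1},\qquad A_{t,1}=-\mathsf H_t\bar A_{t,2}.\tag{19}$$

Hence

$$\|A_{t,2}\|=O(t^{-1}),\qquad\|A_{t,1}\|=O(t^{-3/2}),\qquad\|A_{t,2}-\Omega(t+\cdot)\|=O(t^{-2}).$$

The equality in (8) now gives $\|w\|_{L^2(t,\infty)}=O(t^{-1})$. Summing over dyadic intervals, $\int_t^\infty|w|=O(t^{-1/2})$.

Finally, the equation $J_2(t)=-i\int_t^\infty e^{iz(s-t)}w(s)J_1(s)\,ds$ implies

$$\|A_{t,2}+iw(t+\cdot)\|\le\int_t^\infty|w(s)|\,\|A_{s,1}\|\,ds=O(t^{-2}).$$

So $\|w-i\Omega\|_{L^2(t,\infty)}=O(t^{-2})$, and $t(w-i\Omega)\in L^2(1,\infty)$. Since $w\in L^1$, $J(t)\to e_1$ uniformly in the closed half-plane, and so $y\to\rho e_1$ uniformly on $D_1$. We have proved the following.

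**Theorem 1. For all data satisfying (2), the Neumann value is integrable, with $\int_t^\infty|w|=O(t^{-1/2})$. More precisely,**

$$w(t)=\frac{e^{-i\pi/4}\Lambda}{4\sqrt\pi\,\rho(0)^2}\;t^{-3/2}+w_1(t),\qquad\int_1^\infty t^2|w_1(t)|^2dt<\infty,\tag{20}$$

**where $\Lambda$ is given by (16) and $\rho(0)=\lim_{t\to\infty}\alpha(0,t)$ has modulus one.**

The function $t^{-3/2}$ does not satisfy the condition on $w_1$, so (20) determines its coefficient uniquely.

### 2.6 Illustrative example

Take $q_0=0$ and $v=\epsilon v_1$, with $v_1\in C_c^\infty(0,\infty)$ and $\int v_1\ne0$. The inequalities of §2.1, with $t_0=0$, give $\|w\|=O(\epsilon)$. Hence $y(0,t)=e_1+O(\epsilon)$ on the support of $v$, and

$$\Lambda=2\epsilon\int v_1\,dt+O(\epsilon^2)\ne0$$

for small $\epsilon\neq0$. So the exponent $3/2$ cannot be improved, even for smooth, compactly supported data. To first order in $\epsilon$, (20) is the tail of the linear formula $w=-e^{-i\pi/4}\partial_t^{1/2}v$.

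## 3 The Large Time Behaviour: The Solution

### 3.1 The limiting spectral data

Put $\theta=2kx+4k^2t$. By Theorem 1, every coefficient of (11) other than $-iz$ is integrable in $t$. For $k\in D_2$ a Volterra equation therefore defines $\varphi(x,t,k)$ by two conditions: $e^{-i\theta}\varphi$ solves the same $x$- and $t$-equations as $\psi$, and $\varphi(0,t,k)\to e_2$ as $t\to\infty$. This function is continuous on $D_2$ and analytic inside, and the convergence is uniform on bounded sets.

The determinant $\det(\psi,\varphi)$ is independent of $x$ and $t$, so $\alpha$ converges on $D_2$ as well as on $D_1$. For real $k$, the $t$-derivative of $e^{izt}\beta$ is integrable. Thus, uniformly on bounded sets,

$$\alpha(k,t)\to a(k)\quad(\mathrm{Im}\,k\ge0),\qquad e^{4ik^2t}\beta(k,t)\to b(k)\quad(k\in\mathbb R).\tag{21}$$

On $D_1$ we have $a=\rho\ne0$, and $|a|=1$ for $k\ge0$.

Also $a\to1$ at infinity. On $D_1$ this follows from (14). On $D_2$, repeat (12) with $\kappa=2k/(z-i)$; now $T(t,s)$ is a contraction for $t\ge s$. This gives $y-T(t,0)e_1\to0$ as $k\to\infty$, uniformly in $t$. Since $w\in L^1$, the Riemann–Lebesgue lemma gives $T(t,0)e_1\to e_1$ in the same sense.

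The zero set $\mathcal Z$ of $a$ is therefore a compact subset of some square

$$\mathcal Q=\{-H<\mathrm{Re}\,k<0,\ 0\le\mathrm{Im}\,k<H\}.$$

Choose $t_1$ such that $|\varphi_2(0,t_1,k)|\ge1/2$ on $\mathcal Q$, and put

$$c(k)=e^{4ik^2t_1}\beta(k,t_1)/\varphi_2(0,t_1,k).$$

The solution $\psi-ce^{-i\theta}\varphi$ equals $(a/\varphi_2)e_1$ at $(x,t)=(0,t_1)$. Hence, for each fixed $(x,t)$,

$$(\psi-ce^{-i\theta}\varphi)/a\ \text{ is bounded in }\mathcal Q.\tag{22}$$

Since $\psi\ne0$, the function $c$ does not vanish on $\mathcal Z$. It takes the place of the norming constants.

By (10), $1-a(i\eta)=O(1/\eta)$. The canonical factorization [3, Ch. II] therefore has the form

$$a(k)=\prod_j\frac{k-k_j}{k-\bar k_j}\,\exp\Big(\frac1{2i}\int\frac{d\sigma(s)}{k-s}\Big),\qquad\sum_j\mathrm{Im}\,k_j<\infty,\tag{23}$$

where $\sigma$ is a finite positive measure. Its absolutely continuous part has density $-\pi^{-1}\log|a|^2$, and its singular part is supported in $\mathcal Z$. Define the finite measure

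$$\mu=\sigma+\sum_j4\,\mathrm{Im}\,k_j\;\delta_{\mathrm{Re}\,k_j},$$

which is carried by $(-\infty,0)$. For $\nu\le0$ write

$$a=a_-\,\Theta_\nu\,a_+,$$

where the three factors collect the parts of (23) with real part less than, equal to, and greater than $\nu$. The factor $\Theta_\nu$ is inner, and $\Theta_\nu=1$ unless $\nu$ is an atom of $\mu$.

Lastly, let $e^{-2ikx}\chi$ solve the $x$-equation with $\chi(0,t,k)=e_2$. For $\mathrm{Im}\,k\ge0$ the equation for $\chi$ is contractive as $x$ increases. Hence $|\chi|\le1$, and $\varphi-\chi\to0$ as $t\to\infty$, uniformly in $x\ge0$ and $k\in\mathcal Q$. We have $\det(\psi,\chi)=\alpha$. For real $k$, comparing values at $x=0$ gives

$$\chi=\alpha\psi^\perp+\bar\beta e^{2ikx}\psi,\qquad\psi=-\alpha\chi^\perp+\beta e^{-2ikx}\chi.\tag{24}$$

### 3.2 Division by inner functions

Let $B$ be an inner function whose zeros and singular measure lie in a compact subset of a box $\mathcal Q\cap\{\nu_1<\mathrm{Re}\,k<\nu_2\}$. For $f$ bounded and analytic inside the box, write $f\equiv0$ mod $B$ if $f/B$ is bounded there. We use three elementary facts.

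i) If $f\equiv0$, the maximum principle gives $\sup|f/B|\le\sup|f|/\min|B|$, the minimum being taken over the three non-real sides. So the relation passes to bounded pointwise limits. For $f\in\mathcal H^\infty$ it means that $f/B\in\mathcal H^\infty$.

ii) If $B$ divides $a$, a factor $c$ can be cancelled from the relation, because $c$ is bounded away from zero near $\mathcal Z$. If $B=\Theta_\nu$ and $f\in\mathcal H^\infty$, then $a_\pm f\equiv0$ implies $f\equiv0$, because $\Theta_\nu$ and $a_\pm$ have no common inner factor.

iii) A matrix $E\in\mathcal H^\infty$ with boundary values in $SU(2)$ is constant. Indeed, $\bar E_{11}=E_{22}$ and $\bar E_{21}=-E_{12}$ then also lie in $\mathcal H^\infty$.

### 3.3 The reflectionless solutions

Fix an atom $\nu$ of $\mu$. Let $\Sigma\subset\mathcal Q$ be a closed vertical segment of positive length which starts at $\nu$ and contains the zeros of $\Theta_\nu$. Let $\Sigma^*$ be its mirror image in the real axis. We construct a matrix $P(x,t,k)$, analytic on the Riemann sphere outside $\Sigma^*$ and unitary on $\mathbb R\setminus\{\nu\}$, such that

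$$P(\infty)=I,\qquad\det P=\Theta_\nu,\qquad|P|\le\max(1,|\Theta_\nu|),\tag{25}$$

$$a_-Pe_1-c\,a_+e^{-i\theta}Pe_2\equiv0\mod\Theta_\nu.\tag{26}$$

Suppose first that $\Theta_\nu$ is a finite Blaschke product. Put $\gamma=ca_+/a_-$ and $n=(1,-\gamma e^{-i\theta})^T$. At a zero $k_1$, let $\Pi$ be the orthogonal projection onto $n(k_1)$, and set

$$B_1=\frac{k-k_1}{k-\bar k_1},\qquad P_1=I+(B_1-1)\Pi.$$

The vector $P_1n/B_1$ is again analytic and nonzero near the zeros of $\Theta_\nu$. Repeat the step with this vector until all zeros are used, and let $P$ be the product of the factors, each new one on the left. Then (25) and (26) hold.

This is the standard dressing of the zero solution [4]. Modulo $\Theta_\nu$, the matrix $Pe^{i\theta\sigma_3/2}$ annihilates a vector independent of $x$ and $t$, so its logarithmic derivatives have no poles and form a Lax pair. Thus

$$q_\nu=\lim_{k\to\infty}2ikP_{21}$$

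is a multisoliton solution of the NLS equation. Each zero contributes $4\,\mathrm{Im}\,k_j\,\Pi_{21}$ to it, and $|\Pi_{21}|\le1/2$. Therefore

$$|q_\nu(x,t)|\le\tfrac12\,\mu(\{\nu\}).\tag{27}$$

In the general case, let $\Theta^{(m)}$ be the Blaschke product with the first $m$ zeros of $\Theta_\nu$ and, if $\sigma(\{\nu\})>0$, an $m$-fold zero at $\nu+i\sigma(\{\nu\})/4m$. Then $\Theta^{(m)}\to\Theta_\nu$ locally uniformly off $\Sigma^*$. Construct $P^{(m)}$ as above, with the same $\gamma$.

By (25), the matrices $P^{(m)}$ and their Laurent coefficients at infinity are bounded independently of $m,x,t$. By the Lax equations, so is each of their derivatives in $x$ and $t$. A subsequence therefore converges locally uniformly, with all derivatives. Call its limit $P$ and define $q_\nu$ as before. Then $q_\nu$ solves the NLS equation, and (25) and (27) hold. So does (26), because the constants in §3.2 i) are uniform for large $m$.

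If $\nu$ is not an atom, put $P=I$ and $q_\nu=0$. By (27), the series $\sum_\nu q_\nu$ converges absolutely and uniformly.

### 3.4 Limits along rays

Take any $x_n\ge0$ and $t_n\to\infty$ with $-x_n/4t_n\to\nu\in[-\infty,0]$. A subscript $n$ denotes evaluation at $(x_n,t_n)$. A subscript $\infty$ denotes a locally uniform limit along a subsequence, which exists by Montel's theorem. Since $\mathrm{Im}\,\theta=8t\,\mathrm{Im}\,k\,(\mathrm{Re}\,k+x/4t)$, for each $\delta>0$ we have, boundedly in $\mathrm{Im}\,k>0$,

$$e^{-i\theta_n}\to0\quad(\mathrm{Re}\,k<\nu-\delta),\qquad e^{i\theta_n}\to0\quad(\mathrm{Re}\,k>\nu+\delta).\tag{28}$$

For $\nu=-\infty$, the second limit holds boundedly inside $\mathcal Q$.

*Other velocities.* Consider (26) for an atom $\nu'\ne\nu$. If $\nu'<\nu$, then (28) and §3.2 give $P_\infty e_1\equiv0$ mod $\Theta_{\nu'}$. Hence $P_\infty\,\mathrm{diag}(1/\Theta_{\nu'},1)=I$, by iii). If $\nu'>\nu$, multiply (26) by $e^{i\theta_n}$ first; then $P_\infty\,\mathrm{diag}(1,1/\Theta_{\nu'})=I$. In both cases $P_\infty$ is diagonal, so

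$$q_{\nu'}(x_n,t_n)\to0\qquad(\nu'\ne\nu).\tag{29}$$

If $\nu=-\infty$, then $q(x_n,t_n)\to0$ too, since (4) gives $|q(x,t)|^2\le2\|xq\|\|q_x\|/x\lesssim\langle t\rangle/x$. From now on $\nu$ is finite.

*The real axis.* The limits $\psi_\infty,\chi_\infty$ belong to $\mathcal H^\infty$, and the boundary values converge weak-$*$. Passing to the limit inside the half-plane gives

$$\det(\psi_\infty,\chi_\infty)=a.\tag{30}$$

The functions $e^{i\theta_n}\psi_n$ tend weak-$*$ to zero on $(\nu,\infty)$. Indeed, the integral over a compact subinterval can be moved to a semicircle, where (28) applies. In the same way $e^{-i\theta_n}\chi_n$ tends weak-$*$ to zero on $(-\infty,\nu)$. So (21) and (24) give, almost everywhere,

$$\chi_\infty=a\psi_\infty^\perp\quad(k>\nu),\qquad\psi_\infty=-a\chi_\infty^\perp\quad(k<\nu).$$

Insert these in (30), recalling that $a\ne0$ a.e. We find $|\psi_\infty|=1$ for $k>\nu$ and $|\chi_\infty|=1$ for $k<\nu$. Hence

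$$|\psi_\infty|=|a_-|,\qquad|\chi_\infty|=|a_+|\qquad\text{a.e. on }\mathbb R.\tag{31}$$

*The inner factors.* Let $B$ be the part of the inner factor of $a$ lying in $\mathrm{Re}\,k\le\nu-2\delta$. By (22), $\psi_n-ce^{-i\theta_n}\varphi_n\equiv0$ mod $B$ in the box $\mathrm{Re}\,k<\nu-\delta$. By (28) and §3.2, $B$ divides $\psi_\infty$, so $|\psi_\infty|\le|B|$. Letting $\delta\to0$, the whole inner factor of $a_-$ divides $\psi_\infty$.

The same argument, applied to $e^{i\theta_n}\psi_n-c\varphi_n$ to the right of $\nu$, shows that the inner factor of $a_+$ divides $\chi_\infty$. By (31) the outer factors can be divided out as well. Thus

$$U=(\psi_\infty/a_-,\ \chi_\infty/a_+)\in\mathcal H^\infty,\qquad\det U=\Theta_\nu.$$

On $\mathbb R$ its columns have length one and its determinant has modulus one, so $U$ is unitary there.

*Comparison with $q_\nu$.* The columns of $(a_+\psi,\ a_-\varphi)\,\mathrm{adj}\,P$ are, up to sign,

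$$a_+P_{j2}\,(\psi-ce^{-i\theta}\varphi)-(a_-P_{j1}-ca_+e^{-i\theta}P_{j2})\,\varphi,\qquad j=1,2.$$

They vanish mod $\Theta_\nu$, by (22) and (26). The matrix itself is bounded uniformly along the sequence, so in the limit $a_+a_-U\,\mathrm{adj}\,P_\infty\equiv0$.

By ii), $UP_\infty^{-1}\in\mathcal H^\infty$. By iii), it is a constant element of $SU(2)$. By (10), $U(i\eta)e_1\to e_1$ as $\eta\to\infty$, so this constant is $I$. Therefore

$$\psi_\infty=a_-P_\infty e_1.\tag{32}$$

The expansions (10) are uniform in $n$. Comparing them with (32) as $\eta\to\infty$, the second component gives

$$q(x_n,t_n)-q_\nu(x_n,t_n)\to0.$$

If $\nu$ is not an atom, the first component gives

$$\int_{x_n}^\infty|q(x,t_n)|^2dx\to\lim_{\eta\to\infty}2\eta\,(1-a_-(i\eta))=\mu((-\infty,\nu)).$$

By (27), (29) and dominated convergence, every sequence $(x_n,t_n)$ with $t_n\to\infty$ now has a subsequence along which $q-\sum_\nu q_\nu\to0$. This proves the second result.

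**Theorem 2. For all data satisfying (2), the limit $a(k)$ in (21) exists and its zeros form a compact subset of $\mathrm{Re}\,k<0$. With $\mu$ as in §3.1 and the reflectionless solutions $q_\nu$ of §3.3,**

$$\lim_{t\to\infty}\ \sup_{x\ge0}\Big|q(x,t)-\sum_\nu q_\nu(x,t)\Big|=0.\tag{33}$$

**Moreover, for each $s\ge0$ such that $-s/4$ is not an atom of $\mu$,**

$$\lim_{t\to\infty}\int_{st}^\infty|q(x,t)|^2dx=\mu((-\infty,-s/4)).\tag{34}$$

By (29), $q_\nu$ travels with velocity $-4\nu$. These velocities have a positive lower bound, so no soliton remains at the boundary.

If $a$ has no real zeros, the sum in (33) is finite and its terms are ordinary multisolitons. If in addition the zeros $k_j$ are simple and have distinct real parts, then, uniformly in $x\ge0$,

$$q(x,t)=-\sum_j\frac{4\,\mathrm{Im}\,k_j\;\Gamma_j}{1+|\Gamma_j|^2}+o(1),\qquad\Gamma_j=\frac{c\,a_+}{a_-}(k_j)\;e^{-2ik_jx-4ik_j^2t}.$$

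Here $a_\pm$ are taken at $\nu=\mathrm{Re}\,k_j$. Their ratio gives the shifts caused by the other solitons and by the radiation.

The argument of §§3.2–3.4 also applies to the Cauchy problem on the whole line, for $q_0\in H^2$ with $xq_0\in L^2$. One takes $\varphi=\chi$ to be the left Jost solution, defines $c$ at a point far to the left, and extends $\mathcal Q$ to $|\mathrm{Re}\,k|<H$. Then (33) holds with the supremum over $x\in\mathbb R$, again with no spectral hypothesis.

Theorem 2 gives no rate of convergence, and it describes the radiation only through its mass. The function $a$ is obtained as a limit, not as an explicit expression in $q_0$ and $v$.

## 4 Literature

The evolution equation (11) and the question of the large time behaviour are taken from [1]. There $w$ is eliminated by passing to $\tilde S=S^{-1}(-k)S(k)$. In that notation our $\Lambda$ is $\frac12\lim_{t\to\infty}\partial_k\tilde S_{21}(0,t)$. The eigenfunction $\varphi$ belongs to the simultaneous $x$–$t$ transform of Fokas. With that transform, Fokas, Its and Sung [5] obtained soliton and radiation asymptotics, assuming that $w$ decays and that the spectrum is generic.

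Antonopoulou and Kamvissis [6] studied the decay of $w$ by means of the identities (3), and §2.1 is their argument started at a late time. For the focusing equation their result concerns zero initial data and small $v$. Their 2026 survey [7] records the general focusing case as open. It also states that Schwartz Dirichlet data produce Schwartz Neumann values; by §2.6, in the focusing case this requires the further condition $\Lambda=0$.

The closest results are two recent papers of Antonopoulou, Chatziafratis and Kamvissis, which follow the scattering data of a forced problem in time. Paper [8] treats the defocusing Dirichlet problem. Paper [9] treats the focusing Robin problem and exploits unitarity, as we do. It assumes that the limiting eigenvalues are simple and purely imaginary and that there are no spectral singularities, which it verifies for small forcing of suitable initial data. Both papers give rates, which we do not, and neither covers (1). The homogeneous Robin problem is treated in [10].

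On the whole line, soliton resolution for generic data, with the radiation term and a rate, is due to Borghese, Jenkins and McLaughlin [11]. Inverse scattering with arbitrary spectral singularities was developed by Zhou [12], and the effect of isolated ones at large times was studied by Kamvissis [13]. The density $-\pi^{-1}\log|a|^2$ and the splitting of $a$ at the stationary point go back to [14] and [15]. Limits of solitons of growing order, like those used in §3.3, appear in [16].

Identity (6) is a form of the nonlinear Plancherel identity; see [17] for the $SU(2)$ theory. The passage from smooth spectral data to an integrable potential in §2.5 is a theorem of Baxter type, and a discrete $SU(2)$ version is proved in [18]. The use of weak limits in §3.4 is in the spirit of Remling's theorem on reflectionless limits [19], and of recent work on the Benjamin–Ono [20] and defocusing NLS [21] equations.

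The results which, to our knowledge, are new are: i) the integrability and sharp tail (20) of the Neumann value for focusing data of any size; ii) the resolution (33) and the mass formula (34), with no assumption on the unknown boundary value or on the spectrum.
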